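\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[The mass--critical NLS on tori]{Global well--posedness for the mass--critical nonlinear Schr{\"o}dinger equation on tori at low positive regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

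\begin{abstract}
The defocusing quintic NLS on $\T$ is shown to be globally well--posed in $H^{s}(\T)$ for every $s > 0$ and for data of any size. For large data this was known only when $s > 1/3$. The proof also covers the focusing equation below the mass of the ground state and, for $0 < s < 1$, the mass--critical NLS on every flat torus in every dimension.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the initial value problem
\begin{equation}\label{1.1}
i \partial_{t} u + \partial_{xx} u = \mu |u|^{4} u, \qquad u(0) = \phi \in H^{s}(\T),
\end{equation}
together with its analogue on a flat torus $\T^{d} = \R^{d} / \Gamma$, where $\Gamma$ is any lattice,
\begin{equation}\label{1.2}
i \partial_{t} u + \Delta u = F(u) = \mu |u|^{4/d} u, \qquad u(0) = \phi \in H^{s}(\T^{d}).
\end{equation}
The equation is defocusing if $\mu = 1$ and focusing if $\mu = -1$. Its conserved mass and energy are
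\begin{equation}\label{1.3}
M(u) = \int |u|^{2} dx, \qquad E(u) = \int \frac{1}{2} |\nabla u|^{2} + \frac{\mu}{p} |u|^{p} dx, \qquad p = 2 + \frac{4}{d}.
\end{equation}
The scaling $u \mapsto \lambda^{d/2} u(\lambda^{2} t, \lambda x)$ changes neither the equation nor the mass. Put $M_{\ast} = \infty$ if $\mu = 1$. If $\mu = -1$, let $M_{\ast}$ be the mass of the ground state, the positive radial $H^{1}(\R^{d})$ solution of $\Delta W + W^{1 + 4/d} = W$. On $\R^{d}$, Dodson \cite{Do12, Do15, Do16a, Do16b} proved that every $L^{2}$ solution with mass below $M_{\ast}$ is global and scatters.\medskip

On the circle, Bourgain \cite{Bo93} proved that $(\ref{1.1})$ is locally well--posed for $s > 0$. The exclusion of $s = 0$ comes from a logarithmic loss in the periodic $L^{6}$ Strichartz estimate. At $s = 0$ the flow map is not smooth \cite{Ki14}, and it is observed in \cite{DFGGL26} that it is not uniformly continuous either. The natural goal is therefore global well--posedness for all $s > 0$. Herr and Kwak \cite{HK24, HK26} reached this goal for the cubic equation on the square torus $\T^{2}$. The large data problem for $(\ref{1.1})$ is raised in \cite{Do26, DFGGL26, SY26}, and \cite{Do26} also asks about higher dimensions. We settle both questions.

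\begin{theorem}\label{t1}
For every $s > 0$, the problem $(\ref{1.1})$ is globally well--posed for all $\phi \in H^{s}(\T)$ with $M(\phi) < M_{\ast}$. In particular, the defocusing problem is globally well--posed in all of $H^{s}(\T)$.
\end{theorem}

\begin{theorem}\label{t2}
Let $\T^{d}$ be any flat torus, $d \geq 1$, and let $0 < s < 1$. Then $(\ref{1.2})$ is globally well--posed for all $\phi \in H^{s}(\T^{d})$ with $M(\phi) < M_{\ast}$. For every $\epsilon > 0$,
\begin{equation}\label{1.4}
\| u(t) \|_{H^{s}} \leq C(s, \epsilon, M(\phi), \| \phi \|_{H^{s}}) (1 + |t|)^{(1 - s) \max(1, d/4) + \epsilon}.
\end{equation}
\end{theorem}

Well--posedness means existence, uniqueness in the class described in Section $\ref{s4}$, and continuous dependence in $C([-T, T]; H^{s})$. The mass condition in Theorem $\ref{t1}$ is sharp, since the focusing equation has solutions of mass $M_{\ast}$ that blow up \cite{OT90}. We make no claim about $s = 0$.\medskip

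For large defocusing data, the regularity needed in $(\ref{1.1})$ was lowered to about $\frac{1}{2}$ in \cite{Bo04}, to $\frac{4}{9}$ in \cite{DPST07}, to $\frac{2}{5}$ in \cite{LWX11}, and to $\frac{1}{3}$ by Dodson \cite{Do26}. For small mass, Schippa \cite{Sc24} obtained $s > \frac{1}{3}$, McConnell \cite{Mc26} obtained $s > \frac{131}{624}$, and Skouloudis and Yu \cite{SY26} obtained $s > 0$. When $d = 2$ and $\Gamma$ is the square lattice, the global well--posedness in Theorem $\ref{t2}$ is the theorem of \cite{HK26}. Small mass results on certain irrational tori are in \cite{LSW26}. We know of no earlier result for all $s \in (0, 1)$ on a general two dimensional torus, or in dimension $d \geq 3$.\medskip

The proof has three steps. The first is linear. For frequencies up to $N$ and time intervals of length $N^{-\epsilon}$, the $L^{p}$ Strichartz estimate holds without loss, and only data containing a Euclidean bubble can saturate it (Theorem $\ref{t5}$). Estimates without loss are known on longer, logarithmic time scales on $\T$ \cite{SY26} and on special two dimensional tori \cite{HK24, LSW26}. In general dimension they were known on intervals whose length is a fixed negative power of $N$ \cite{BGT04, Qu26}. We argue by induction on frequency, using the decoupling theorem of \cite{BD15}. The inverse theorem is the essential point for large data. On logarithmic time scales the inverse theorem of \cite{HK26} requires deep additive combinatorics, but on our shorter intervals the arithmetic examples disappear.\medskip

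The second step combines the inverse theorem with the scattering theory on $\R^{d}$ to prove the long time Strichartz estimate
\begin{equation}\label{1.5}
\| u \|_{L^{p}([0, 1] \times \T^{d})} \lesssim (1 + \| u \|_{L^{\infty}([0, 1]; H^{s})})^{\epsilon}
\end{equation}
for solutions of $(\ref{1.2})$. The concentration compactness scheme is modeled on \cite{IP12, HK26}.\medskip

The third step is a version of the $I$--method \cite{CKSTT02}. Given $(\ref{1.5})$, the increment of $E(P_{\leq L} u)$ in unit time is smaller than its natural size $L^{2 - 2s}$ by a power of $L$, however small $s$ is. The idea that the $I$--method can absorb the shortness of the intervals on which Strichartz estimates have no loss comes from \cite{Sc24, Mc26, SY26}.

\begin{remark}[Notation]
By scaling we assume that $\T^{d}$ has volume one. Constants may depend on $d$ and $\Gamma$. We set $a = 4/d$ and $\beta = \min(1, a)$. Frequencies lie in the lattice $\Gamma^{\ast} = \{ \xi : \xi \cdot \Gamma \subset 2 \pi \mathbb{Z} \}$, for which we fix a basis $b_{1}, \dots, b_{d}$. The spectrum of $f$ is the support of $\hat{f}$. A cube of side $\lambda$ is a set $\{ \xi_{0} + \sum n_{i} b_{i} : 0 \leq n_{i} < \lambda \} \subset \Gamma^{\ast}$. For dyadic $\lambda \geq 1$, $\cD_{\lambda}$ is the family of such cubes with $\xi_{0} \in \lambda \Gamma^{\ast}$.

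For $\Omega \subset \Gamma^{\ast}$, $P_{\Omega}$ is the sharp projection onto $\Omega$. The smooth projection $P_{\leq L}$ has an even symbol with values in $[0, 1]$, equal to $1$ for $|\xi| \leq L$ and to $0$ for $|\xi| \geq 2L$. Also $P_{1} = P_{\leq 1}$, and $P_{L} = P_{\leq L} - P_{\leq L/2}$ for dyadic $L \geq 2$. For a measurable set of times $X$, $L^{q}(X)$ means $L^{q}(X \times \T^{d})$. These norms of free solutions are invariant under the Galilean transformations $f \mapsto e^{i \xi \cdot x} f$, $\xi \in \Gamma^{\ast}$. Finally, $\cF$ is a fundamental parallelepiped for $\Gamma$ centered at the origin, and $[x]$ is the representative of $x$ in $\cF$.
\end{remark}

\section{Results on $\R^{d}$}
We begin with the Euclidean results that will be used. The first is the spacetime bound of \cite{Do12, Do15, Do16a, Do16b}. The linear dependence on $\| \phi \|_{L^{2}}$ and the case $t_{\ast} = -\infty$ follow from that bound and the standard local theory.

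\begin{theorem}\label{t3}
Let $M < M_{\ast}$. If $\phi \in L^{2}(\R^{d})$, $M(\phi) \leq M$, and $-\infty \leq t_{\ast} < \infty$, then
\begin{equation}\label{2.1}
V(t) = e^{it \Delta} \phi - i \int_{t_{\ast}}^{t} e^{i(t - t') \Delta} F(V(t')) dt'
\end{equation}
has a global solution, and $\| V \|_{L^{p}(\R^{1 + d})} \leq C(M) \| \phi \|_{L^{2}}$.
\end{theorem}

\begin{theorem}\label{t4}
There are $q \in (2, p)$ and $\theta_{0} \in (0, 1)$ such that the following hold on $\R^{d}$.

\noindent (a) If $\hat{h}$ is supported in a ball of radius $\lambda$, then $\| e^{it \Delta} h \|_{L^{q}(\R^{1 + d})} \lesssim \lambda^{d - (d + 2)/q} \| \hat{h} \|_{L^{\infty}}$.

\noindent (b) With the supremum taken over all balls,
\[
\| e^{it \Delta} h \|_{L^{p}(\R^{1 + d})} \lesssim \| h \|_{L^{2}}^{1 - \theta_{0}} \big( \sup_{B} |B|^{-1/2} \| \hat{h} \|_{L^{1}(B)} \big)^{\theta_{0}}.
\]

\noindent (c) Suppose $\| h_{n} \|_{L^{2}} \leq 1$ and $\| e^{it \Delta} h_{n} \|_{L^{p}(\tau_{n} \times \R^{d})} \geq c > 0$ for some intervals $\tau_{n}$. Along a subsequence there are $t_{n} \in \tau_{n}$, $x_{n}, \xi_{n} \in \R^{d}$, and $\lambda_{n}$ with $\inf_{n} \lambda_{n}^{2} |\tau_{n}| > 0$, such that
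\[
\lambda_{n}^{-d/2} (e^{-i \xi_{n} \cdot x} e^{it_{n} \Delta} h_{n})(x_{n} + y / \lambda_{n}) \rightharpoonup \phi(y) \quad \text{in } L^{2}, \qquad \| \phi \|_{L^{2}} \gtrsim c^{p/(p - 2)}.
\]
\end{theorem}

\begin{proof}
Part (a) is the restriction estimate for $q > \frac{2(d + 3)}{d + 1}$, see \cite{Zy74, Ta03}. Part (b) is the refined Strichartz estimate of \cite{BV07, CK07}, combined with H{\"o}lder's inequality. See also Section 4 of \cite{KV13}.

For (c), use the profile decomposition \cite{MV98, CK07, BV07}. Up to a remainder that is small in $L^{p}$, it writes $e^{it \Delta} h_{n}$ as a sum of images of free solutions $e^{it \Delta} \phi^{j}$ under the symmetries. These images are asymptotically orthogonal in $L^{p}$, $\sum \| \phi^{j} \|_{L^{2}}^{2} \leq 1$, and each $\phi^{j}$ is a weak limit of the stated form. Hence for some $j$, along a subsequence, the $L^{p}$ norm of $e^{it \Delta} \phi^{j}$ on $\lambda_{n}^{2}(\tau_{n} - t_{n}) \times \R^{d}$ is $\gtrsim c^{p/(p - 2)}$. This bounds $\| \phi^{j} \|_{L^{2}}$ and $\lambda_{n}^{2} |\tau_{n}|$ from below and $\lambda_{n}^{2} \dist(t_{n}, \tau_{n})$ from above. Moving $t_{n}$ to the nearest point of $\tau_{n}$, and moving $x_{n}$ with velocity $2 \xi_{n}$, changes the weak limit by a unitary operator.
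\end{proof}

Parts (a) and (b) remain valid on the torus for as long as waves do not wrap around it. For dyadic $\lambda$, let $\cA_{\lambda}$ be the set of functions on $\T^{d}$ with
\begin{equation}\label{2.2}
\| \hat{f} \|_{\ell^{\infty}} \leq \lambda^{-d/2}, \qquad \| \hat{f} \|_{\ell^{1}} \leq \lambda^{d/2}.
\end{equation}
This set is preserved by $e^{it \Delta}$ and by every $P_{\Omega}$, and it lies in the unit ball of $L^{2}$. Define
\begin{equation}\label{2.3}
m_{\lambda}(f, X) = \sup_{Q \in \cD_{\lambda}} \sup_{t \in X} \lambda^{-d/2} \| e^{it \Delta} P_{Q} f \|_{L^{\infty}(\T^{d})} \leq \sup_{Q \in \cD_{\lambda}} \| P_{Q} f \|_{L^{2}}.
\end{equation}

\begin{lemma}\label{l1}
Suppose the spectrum of $g$ has diameter at most $\ell$, $\ell \geq 1$, and $\diam X \leq 1/\ell$. Then $\| e^{it \Delta} g \|_{L^{p}(X)} \lesssim \| g \|_{L^{2}}$. If $g \in \cA_{\lambda}$, then also
\begin{equation}\label{2.4}
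\| e^{it \Delta} g \|_{L^{p}(X)} \lesssim m_{\lambda}(g, X)^{\theta_{1}}, \qquad \theta_{1} = \theta_{1}(d) > 0.
\end{equation}
\end{lemma}

\begin{proof}
By the symmetries we may assume $|\xi| \leq \ell$ on the spectrum and $X \subset [0, 1/\ell]$. Let $\Pi = \{ \sum \omega_{i} b_{i} : 0 \leq \omega_{i} < 1 \}$. Then
\[
e^{i(x \cdot \xi - t |\xi|^{2})} = \frac{1}{|\Pi|} \int_{\Pi} e^{i(x \cdot (\xi + \omega) - t |\xi + \omega|^{2})} \exp \Big( -i x \cdot \omega + i (\ell t) \frac{2 \xi \cdot \omega + |\omega|^{2}}{\ell} \Big) d\omega.
\]
Expand the last factor as a power series in the bounded variables $x \in \cF$ and $\ell t$. This gives, for any $r \geq 1$,
\begin{equation}\label{2.5}
\| e^{it \Delta} g \|_{L^{r}(X)} \lesssim \sup \Big\{ \| e^{it \Delta} h \|_{L^{r}(\R^{1 + d})} : |\hat{h}| \leq \sum_{\xi} |\hat{g}(\xi)| 1_{\xi + \Pi} \Big\}.
\end{equation}
The first assertion follows from the Euclidean Strichartz estimate.

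Now let $g \in \cA_{\lambda}$, $m = m_{\lambda}(g, X) \leq 1$, and $0 < \eta \leq 1$. Let $g'$ be the sum of those $P_{Q} g$, $Q \in \cD_{\lambda}$, whose $L^{2}$ norm is at most $\eta$. If $h$ is dominated by $g'$ as in $(\ref{2.5})$ and $B$ has radius $\rho \lambda$, then
\[
|B|^{-1/2} \| \hat{h} \|_{L^{1}(B)} \lesssim \min(\rho^{-d/2}, (1 + \rho)^{d/2} \eta) \lesssim \eta^{1/2}.
\]
By Theorem $\ref{t4}$(b), $g'$ contributes $O(\eta^{\theta_{0}/2})$. At most $\eta^{-2}$ cubes remain. For each of them, $e^{it \Delta} P_{Q} g$ has $L^{q}(X)$ norm $O(\lambda^{d/2 - (d + 2)/q})$ by Theorem $\ref{t4}$(a), and $L^{\infty}(X)$ norm at most $m \lambda^{d/2}$. Its $L^{p}(X)$ norm is therefore $O(m^{1 - q/p})$. Choose $\eta$ to be a small power of $m$.
\end{proof}

\section{A Strichartz estimate without loss on the torus}
Given time intervals $J_{n}$, a \emph{frame} is a sequence $(\lambda_{n}, \xi_{n}, t_{n}, x_{n}) \in [1, \infty) \times \Gamma^{\ast} \times J_{n} \times \T^{d}$ with $\lambda_{n} \rightarrow \infty$. It defines operators $G_{n} : L^{2}(\R^{d}) \rightarrow L^{2}(\T^{d})$,
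\begin{equation}\label{3.1}
G_{n} \phi = e^{-it_{n} \Delta} \big( \lambda_{n}^{d/2} e^{i \xi_{n} \cdot x} \phi(\lambda_{n} [x - x_{n}]) \big).
\end{equation}
The adjoint $G_{n}^{\ast}$ is an isometry, and $G_{n}^{\ast} G_{n}$ converges strongly to the identity. If $\hat{\phi} \in C_{0}^{\infty}$, let $\tilde{G}_{n} \phi$ be defined by summing over all representatives of $x - x_{n}$ in $(\ref{3.1})$. Then $\| G_{n} \phi - \tilde{G}_{n} \phi \|_{L^{2}} \rightarrow 0$, and
\begin{equation}\label{3.2}
\widehat{\tilde{G}_{n} \phi}(\xi) = \lambda_{n}^{-d/2} \hat{\phi} \Big( \frac{\xi - \xi_{n}}{\lambda_{n}} \Big) e^{it_{n} |\xi|^{2} - i (\xi - \xi_{n}) \cdot x_{n}}.
\end{equation}
Galilean transformations and time translations take frames to frames, up to constant phases.

\begin{theorem}\label{t5}
Let $0 < \epsilon \leq 1$.

\noindent (a) If $f$ has spectrum in $|\xi| \leq 2N$, $N \geq 1$, and $J$ is an interval with $|J| \leq N^{-\epsilon}$, then
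\begin{equation}\label{3.3}
\| e^{it \Delta} f \|_{L^{p}(J)} \lesssim_{\epsilon} \| f \|_{L^{2}}.
\end{equation}

\noindent (b) Suppose $N_{n} \rightarrow \infty$, $|J_{n}| \leq N_{n}^{-\epsilon}$, $f_{n}$ has spectrum in $|\xi| \leq 2N_{n}$, $\| f_{n} \|_{L^{2}} \leq 1$, and $\| e^{it \Delta} f_{n} \|_{L^{p}(J_{n})} \geq c > 0$. Then along a subsequence there is a frame such that $G_{n}^{\ast} f_{n} \rightharpoonup \phi$, where $\| \phi \|_{L^{2}} \geq c'(c, \epsilon) > 0$.
\end{theorem}

The proof uses two more known facts. The first is decoupling. Fix a Schwartz function $\psi$ on $\R$ with $|\psi| \geq 1$ on $[0, 1]$ and $\hat{\psi}$ supported in $[-1, 1]$. Let $u$ be a free solution with spectrum in a cube of side $N$, and let $1 \leq \nu \leq \ell \leq N$, with $\ell$ dyadic. The spacetime Fourier support of $\psi(\nu^{2}(t - t_{0})) u$ is within $\ell^{2}$ of the paraboloid. Theorem 1.1 of \cite{BD15}, rescaled and applied with a spatial cutoff whose width tends to infinity, gives for every $\kappa > 0$
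\[
\| u \|_{L^{p}([t_{0}, t_{0} + \nu^{-2}])}^{2} \lesssim_{\kappa} N^{2 \kappa} \sum_{Q \in \cD_{\ell}} \| \psi(\nu^{2}(t - t_{0})) P_{Q} u \|_{L^{p}(\R)}^{2}.
\]
Sum over the intervals of length $\nu^{-2}$ in a tiling of $\R$ that meet a given set $Y$, and use Minkowski's inequality. The result is
\begin{equation}\label{3.4}
\| u \|_{L^{p}(Y)}^{2} \lesssim_{\kappa} N^{2 \kappa} \sum_{Q \in \cD_{\ell}} \| w^{1/p} P_{Q} u \|_{L^{p}(\R)}^{2}, \qquad w(t) \lesssim_{m} (1 + \nu^{2} \dist(t, Y))^{-m} \quad \text{for all } m.
\end{equation}
The second fact is van der Corput's second derivative test, Theorem 2.2 of \cite{GK91}. Applied along lines parallel to $b_{1}$, it gives for any cube $Q$ of side $\lambda$
\begin{equation}\label{3.5}
\Big| \sum_{\xi \in Q} e^{i(x \cdot \xi - t |\xi|^{2})} \Big| \lesssim \lambda^{d} \big( |t|^{1/2} + (\lambda^{2} |t|)^{-1/2} \big).
\end{equation}

The next lemma is the usual large values argument, as in \cite{Bo93}.

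\begin{lemma}\label{l2}
Let $Q \in \cD_{\lambda}$, $\| f \|_{L^{2}} \leq 1$, and $C |J|^{1/4} \leq \eta \leq 1$, where $J$ is an interval and $C$ is a large constant. The set of $t \in J$ with $\| e^{it \Delta} P_{Q} f \|_{L^{\infty}} \geq \eta \lambda^{d/2}$ can be covered by $O(\eta^{-6})$ intervals of length $\lambda^{-2}$.
\end{lemma}

\begin{proof}
Take $n$ times $t_{i}$ in this set that are $C^{4} \eta^{-4} \lambda^{-2}$ separated. There are points $x_{i}$ such that the unit vectors $e_{i} = \lambda^{-d/2} \sum_{\xi \in Q} e^{i(\xi \cdot (x - x_{i}) + t_{i} |\xi|^{2})}$ satisfy $|\langle f, e_{i} \rangle| \geq \eta$. By $(\ref{3.5})$, $|\langle e_{i}, e_{j} \rangle| \leq \eta^{2}/2$ for $i \neq j$. For suitable unimodular $c_{i}$, $n^{2} \eta^{2} \leq \| \sum c_{i} e_{i} \|_{L^{2}}^{2} \leq n + n^{2} \eta^{2}/2$. Thus $n \leq 2 \eta^{-2}$, which proves the lemma.
\end{proof}

If only a few cubes and a few time intervals are involved, the problem reduces to the setting of Lemma $\ref{l1}$.

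\begin{lemma}\label{l3}
There is a positive integer $C_{0} = C_{0}(d)$ such that the following holds for large $R$ and dyadic $\lambda \geq R^{C_{0}}$. Suppose $\| g \|_{L^{2}} \leq 1$ and the spectrum of $g$ is covered by at most $R$ cubes of $\cD_{\lambda}$. Suppose $\diam X \leq R^{-2C_{0}}$ and $X$ is covered by at most $R$ intervals of length $\lambda^{-2}$. Then there is $\ell \geq 1$, a grouping of the cubes into sets $\Omega_{j}$, and a partition of $X$ into sets $X_{i}$, such that
\begin{equation}\label{3.6}
\diam \Omega_{j} \leq \ell, \qquad \diam X_{i} \leq (R \ell)^{-1}, \qquad \dist(\Omega_{j}, \Omega_{j'}) \geq R \lambda \quad (j \neq j'),
\end{equation}
and
\begin{equation}\label{3.7}
\| e^{it \Delta} g \|_{L^{p}(X)} \lesssim \max_{i, j} \| e^{it \Delta} P_{\Omega_{j}} g \|_{L^{p}(X_{i})}^{1 - 2/p} + R^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $D = R^{7(d + 2)}$ and $D' = (R^{4} D^{2})^{d + 2}$, and choose $C_{0}$ so that $R^{C_{0}} \geq R^{4} D D'$. Join two of the cubes if their distance is less than $D \lambda$, and let $\Omega_{j}$ be the unions of the connected components. Each $\Omega_{j}$ lies in a cube $Q_{j}$ of side $\sim \ell$ and diameter at most $\ell$, where $\ell \sim R D \lambda$. Join two of the intervals if their distance is less than $D' \lambda^{-2}$, and let $X_{i}$ be the parts of $X$ in the components. Then $(\ref{3.6})$ holds. Write $u = e^{it \Delta} g$ and $u_{j} = P_{\Omega_{j}} u$.

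Let $Q, Q' \in \cD_{\lambda}$ be at distance at least $D \lambda$, and let $\tau = [t_{0}, t_{0} + \lambda^{-2}]$. Fix $\zeta$ and consider $|\xi|^{2} + |\zeta - \xi|^{2}$ on the set where $\xi \in Q$ and $\zeta - \xi \in Q'$. In one of the directions $b_{i}$ its derivative has constant sign and size $\gtrsim D \lambda$. Hence it lies in a given interval of length $2 \lambda^{2}$ at no more than $O(\lambda^{d - 1}(1 + \lambda / D)) = O(\lambda^{d} / D)$ points. Multiplying by $\psi(\lambda^{2}(t - t_{0}))$ and using Plancherel's theorem,
\[
\| P_{Q} u \, P_{Q'} u \|_{L^{2}(\tau)} \lesssim \lambda^{d/2 - 1} D^{-1/2}.
\]
The same product is at most $\lambda^{-2}$ in $L^{1}(\tau)$ and at most $\lambda^{d}$ in $L^{\infty}(\tau)$. By H{\"o}lder's inequality its $L^{p/2}(\tau)$ norm is $O(D^{-1/(d + 2)}) = O(R^{-7})$. Summing over $Q$, $Q'$, and $\tau$, the function $\max_{j \neq j'} |u_{j} u_{j'}|$ is $O(R^{-4})$ in $L^{p/2}(X)$. Since $|u| \leq \max_{j} |u_{j}| + R \max_{j \neq j'} |u_{j} u_{j'}|^{1/2}$,
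\begin{equation}\label{3.8}
\| u \|_{L^{p}(X)} \leq \Big( \sum_{i, j} \| u_{j} \|_{L^{p}(X_{i})}^{p} \Big)^{1/p} + O(R^{-1}).
\end{equation}

Now fix $j$, and let $U_{i} = 1_{X_{i}}(t) e^{it \Delta} P_{Q_{j}}$. By Lemma $\ref{l1}$, $\| U_{i} \|_{L^{2} \rightarrow L^{p}} \lesssim 1$. If $t$ is a difference of times in distinct sets $X_{i}$, then $(\ref{3.5})$ bounds the $L^{1} \rightarrow L^{\infty}$ norm of $e^{it \Delta} P_{Q_{j}}$ by $O(\ell^{d} D'^{-1/2})$. Interpolate with the $L^{2}$ bound and use H{\"o}lder's inequality in time. For $i \neq i'$,
\[
\| U_{i} U_{i'}^{\ast} \|_{L^{p'} \rightarrow L^{p}} \lesssim |X|^{2/p} (\ell^{d} D'^{-1/2})^{1 - 2/p} = (|X| \ell^{2})^{\frac{d}{d + 2}} D'^{-\frac{1}{d + 2}} \lesssim R^{-1}.
\]
There are at most $R$ indices $i$, so $\| \sum_{i} U_{i}^{\ast} H_{i} \|_{L^{2}}^{2} \lesssim \sum_{i} \| H_{i} \|_{L^{p'}}^{2}$. By duality, $\sum_{i} \| u_{j} \|_{L^{p}(X_{i})}^{2} \lesssim \| P_{\Omega_{j}} g \|_{L^{2}}^{2}$. Summing in $j$ and returning to $(\ref{3.8})$ proves $(\ref{3.7})$.
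\end{proof}

For the rest of the section $K$ is a large dyadic number, $k > 32 d C_{0}$ is a fixed integer, and
\begin{equation}\label{3.9}
R = K^{32 d}, \qquad \lambda_{0} = R^{C_{0}}, \qquad T = \lambda_{0}^{-2}.
\end{equation}
We fix a cube $Q_{\ast} \in \cD_{K^{k}}$. The notation $x \lessapprox y$ means that $x \leq C(k, \kappa) K^{\kappa} y$ for every $\kappa > 0$. In the next proposition, decoupling is used only on terms that already gain a power of $K$. What is left over is handled by Lemma $\ref{l3}$, which has no loss.

\begin{proposition}\label{p1}
Let $\theta = \min(2/p, \theta_{1}(1 - 2/p))$. Let $\lambda = \lambda_{0} / K$, or let $\lambda \in [\lambda_{0}, K^{k}]$ be dyadic. If $f \in \cA_{\lambda}$ has spectrum in $Q_{\ast}$, $\diam X \leq T$, and $m_{\lambda}(f, X) \leq K^{-1}$, then
\begin{equation}\label{3.10}
\| e^{it \Delta} f \|_{L^{p}(X)} \lessapprox K^{-\theta}.
\end{equation}
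\end{proposition}

\begin{proof}
If $\lambda = \lambda_{0} / K$, then
\begin{equation}\label{3.11}
\| e^{it \Delta} f \|_{L^{p}(X)}^{p} \leq |X| \, \| \hat{f} \|_{\ell^{1}}^{p - 2} \| f \|_{L^{2}}^{2} \leq T \lambda^{2} = K^{-2}.
\end{equation}
If $\lambda \geq \lambda_{0}$, let $\nu$ be the power of $K$ with $\rho = \lambda / \nu \in [K, K^{2})$. Either $\nu = \lambda_{0} / K$ or $\nu \geq \lambda_{0}$, so we may assume the proposition at scale $\nu$. The induction has at most $k$ steps, so a factor $\lessapprox 1$ may be lost in each.

Let $J \supset X$ be an interval of length $T$. Put $\eta = K^{-2d - 1}$ and $\nu_{\ast} = \max(\nu, \lambda_{0})$. For $Y \subset J$, let $Y^{+}$ be the $K \nu_{\ast}^{-2}$ neighborhood of $Y$.

\begin{claim}\label{c1}
Suppose $g \in \cA_{\lambda}$ has spectrum in $Q_{\ast}$, $Y \subset J$, and $m_{\nu}(g, Y^{+}) \leq \eta$. If $\nu < \lambda_{0}$, suppose also that $\| P_{Q} g \|_{L^{2}} \leq \eta$ for all $Q \in \cD_{\lambda}$. Then $\| e^{it \Delta} g \|_{L^{p}(Y)} \lessapprox K^{-\theta}$.
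\end{claim}

\begin{proof}[Proof of claim]
Call a dyadic cube $B \subset Q_{\ast}$ a block if it is maximal subject to
\[
\| \hat{g} \|_{\ell^{1}(B)} \leq \rho^{-d} \lambda^{d/2}.
\]
Every cube of $\cD_{\nu}$ satisfies this inequality. If $\nu < \lambda_{0}$, so does every cube of $\cD_{\lambda}$, because $\eta \leq \rho^{-d}$. Thus the blocks partition $Q_{\ast}$ and have side at least $\nu_{\ast}$. By maximality and $(\ref{2.2})$, there are at most $2^{d} \rho^{d}$ blocks of any given side.

For each block, $g_{B} = \rho^{d/2} P_{B} g$ belongs to $\cA_{\nu}$, and $m_{\nu}(g_{B}, Y^{+}) \leq \rho^{d/2} \eta \leq K^{-1}$. Let $w$ be the weight in $(\ref{3.4})$, with $\nu_{\ast}$ in place of $\nu$. Since $\nu_{\ast}^{2} T \geq 1$, we have $w \lesssim (1 + |n|)^{-2}$ on $J + nT$. Apply the inductive hypothesis to each set $Y^{+} \cap (J + nT)$, $n \in \mathbb{Z}$. The integral of $w$ over the complement of $Y^{+}$ is smaller than any power of $1/K$, while $|e^{it \Delta} g_{B}| \leq K^{kd/2}$. Therefore $\| w^{1/p} e^{it \Delta} g_{B} \|_{L^{p}(\R)} \lessapprox K^{-\theta}$. By $(\ref{3.4})$, the blocks of one side together contribute
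\[
\lessapprox (2^{d} \rho^{d})^{1/2} \rho^{-d/2} K^{-\theta} \lesssim K^{-\theta}.
\]
There are $O(k \log K)$ possible sides, so the claim follows.
\end{proof}

Write $f = f' + f''$, where $f'$ is the sum of those $P_{Q} f$, $Q \in \cD_{\lambda}$, whose $L^{2}$ norm is at most $\eta$. By $(\ref{2.3})$, Claim $\ref{c1}$ applies to $f'$ with $Y = J$. The spectrum of $f''$ is covered by $\eta^{-2} \leq R$ cubes of $\cD_{\lambda}$. We now find a set $Z$, covered by $R$ intervals of length $\lambda^{-2}$, such that
\begin{equation}\label{3.12}
\| e^{it \Delta} f'' \|_{L^{p}(J \setminus Z)} \lessapprox K^{-\theta}.
\end{equation}

\noindent \textbf{Case 1:} $\nu = \lambda_{0} / K$. Then $\lambda^{2} T < K^{2}$, and we take $Z = J$.\medskip

\noindent \textbf{Case 2:} $\nu \geq \lambda_{0}$. The spectrum of $f''$ is covered by $\eta^{-2} \rho^{d}$ cubes of $\cD_{\nu}$, and $|J^{+}| \leq 3KT$. By Lemma $\ref{l2}$, the set of $t \in J^{+}$ with $m_{\nu}(f'', \{ t \}) > \eta$ is covered by $O(\eta^{-8} \rho^{d})$ intervals of length $\nu^{-2}$. Let $Z$ be the $K \nu^{-2}$ neighborhood of this set. It is covered by $O(\eta^{-8} \rho^{d + 2} K) = O(K^{18 d + 13})$ intervals of length $\lambda^{-2}$, which is fewer than $R$. Claim $\ref{c1}$ with $Y = J \setminus Z$ gives $(\ref{3.12})$.\medskip

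Finally, apply Lemma $\ref{l3}$ to $f''$ on $X \cap Z$. Each $P_{\Omega_{j}} f''$ belongs to $\cA_{\lambda}$, and $m_{\lambda}(P_{\Omega_{j}} f'', X_{i}) \leq K^{-1}$. By $(\ref{2.4})$ and $(\ref{3.7})$,
\[
\| e^{it \Delta} f'' \|_{L^{p}(X \cap Z)} \lesssim K^{-\theta_{1}(1 - 2/p)} + R^{-1}.
\]
This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t5}$]
For bounded $N$, $(\ref{3.3})$ follows from Bernstein's inequality, so let $N$ be large. Fix $k$ with $k \epsilon \geq 64 d C_{0} + 2$. Let $K$ be the least dyadic number such that some cube of side $K^{k}$ contains all frequencies $|\xi| \leq 2N$. Then $|J| \leq T / K$. After a Galilean transformation, $f$ has spectrum in $Q_{\ast}$. Assume $\| f \|_{L^{2}} \leq 1$.\medskip

\noindent \textbf{Step 1: Atoms.} Let $f_{0}$ be the part of $f$ on which $|\hat{f}| > \lambda_{0}^{-d/2}$. Then $\| \hat{f}_{0} \|_{\ell^{1}} \leq \lambda_{0}^{d/2}$, and as in $(\ref{3.11})$, $\| e^{it \Delta} f_{0} \|_{L^{p}(J)} \leq K^{-1/p}$. For dyadic $\lambda \in [\lambda_{0}, K^{k}]$, let $f_{\lambda}$ be the part on which
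\[
(2 \lambda)^{-d/2} < |\hat{f}| \leq \lambda^{-d/2},
\]
omitting the lower bound when $\lambda = K^{k}$. Then $2^{-d/2} f_{\lambda} \in \cA_{\lambda}$. Call the functions $P_{Q} f_{\lambda}$, $Q \in \cD_{\lambda}$, the atoms of scale $\lambda$. Distinct atoms have disjoint spectra. An atom is heavy if its $L^{2}$ norm exceeds $K^{-1}$, so at most $K^{2}$ atoms are heavy. By $(\ref{2.3})$ and Proposition $\ref{p1}$, applied at each scale, the other atoms contribute $\lessapprox K^{-\theta}$ to the $L^{p}(J)$ norm.\medskip

\noindent \textbf{Step 2: Clusters.} Let $\sigma = \log_{2} K$. Mark the scales of all atoms of norm at least $\sigma^{-1/8}$. At most $\sigma^{1/4}$ scales are marked. Between any two consecutive powers of $K$ we may therefore choose a cut whose ratio to every marked scale lies outside $[2^{-\sqrt{\sigma}}, 2^{\sqrt{\sigma}}]$. The cuts divide the scales into at most $k + 1$ windows. Two scales in the same window have ratio at most $K^{2}$.

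Fix a window, let $\bar{\lambda}$ be its largest scale, and let $h$ be the sum of the heavy atoms in it. The spectrum of $h$ is covered by $K^{2}$ cubes of $\cD_{\bar{\lambda}}$. Let $Z$ be the set of $t \in J$ at which the free evolution of one of these atoms, of scale $\lambda$ say, has supremum at least $K^{-1} \lambda^{d/2}$. By Lemma $\ref{l2}$, $Z$ is covered by $O(K^{12})$ intervals of length $\bar{\lambda}^{-2}$. Proposition $\ref{p1}$, applied at each scale, gives $\| e^{it \Delta} h \|_{L^{p}(J \setminus Z)} \lessapprox K^{-\theta}$. On $Z$ we apply Lemma $\ref{l3}$ at scale $\bar{\lambda}$. Call the resulting functions $P_{\Omega_{j}} h$ clusters. Each is a sum of atoms. Adding up the windows,
\begin{equation}\label{3.13}
\| e^{it \Delta} f \|_{L^{p}(J)} \lesssim_{k} \| e^{it \Delta} g \|_{L^{p}(\tau)}^{1 - 2/p} + K^{-\theta/2}.
\end{equation}
Here $g$ is a cluster (or zero) whose spectrum has diameter at most $\ell$, and $\tau \subset J$ is an interval with $|\tau| \leq (R \ell)^{-1}$. Lemma $\ref{l1}$ now proves (a).\medskip

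\noindent \textbf{Step 3: A bubble in a cluster.} In the situation of (b), $(\ref{3.13})$ provides $g_{n}$, $\tau_{n}$, $\ell_{n}$ with $\ell_{n} |\tau_{n}| \rightarrow 0$ and $\| e^{it \Delta} g_{n} \|_{L^{p}(\tau_{n})} \gtrsim_{c, \epsilon} 1$. For this step, use the symmetries to assume that $0 \in \tau_{n}$ and that $|\xi| \leq \ell_{n}$ on the spectrum of $g_{n}$. Take $\chi \in C_{0}^{\infty}(\R^{d})$ with $0 \leq \chi \leq 1$ and $\chi = 1$ on $\cF$, and regard $g_{n}$ as a periodic function. Then $(i \partial_{t} + \Delta)(\chi e^{it \Delta} g_{n})$ is $O(\ell_{n} |\tau_{n}|)$ in $L_{t}^{1} L_{x}^{2}(\tau_{n} \times \R^{d})$. By the Euclidean Strichartz estimates,
\[
\chi e^{it \Delta} g_{n} - e^{it \Delta_{\R^{d}}} (\chi g_{n}) \rightarrow 0 \qquad \text{in } (L_{t, x}^{p} \cap L_{t}^{\infty} L_{x}^{2})(\tau_{n} \times \R^{d}).
\]
Apply Theorem $\ref{t4}$(c) to a fixed multiple of $\chi g_{n}$. Since $|\tau_{n}| \leq T / K$, the resulting scales satisfy $\lambda_{n} / \lambda_{0} \rightarrow \infty$. Along a subsequence, $\chi(x_{n} + y / \lambda_{n})$ tends locally uniformly to a constant in $[0, 1]$. Replacing $\xi_{n}$ by a nearest point of $\Gamma^{\ast}$ changes the weak limit only by a phase. We obtain a frame with $G_{n}^{\ast} g_{n} \rightharpoonup \phi$ and $\| \phi \|_{L^{2}} \geq c'(c, \epsilon)$.\medskip

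\noindent \textbf{Step 4: The other atoms do not cancel the bubble.} It remains to show that $G_{n}^{\ast}(f_{n} - g_{n}) \rightharpoonup 0$. Let $\hat{\varphi} \in C_{0}^{\infty}$. By $(\ref{2.2})$ and $(\ref{3.2})$, any sum of atoms of scale $\lambda$ has inner product
\[
O \big( \min(\lambda / \lambda_{n}, \lambda_{n} / \lambda)^{d/2} \big)
\]
with $\tilde{G}_{n} \varphi$. The inner product of $f_{0}$ with $\tilde{G}_{n} \varphi$ is $O((\lambda_{0} / \lambda_{n})^{d/2}) = o(1)$. Only boundedly many atoms of scale $\sim \lambda_{n}$ meet the spectrum of $\tilde{G}_{n} \varphi$. So if a sum of atoms has inner product $\gtrsim 1$ with $\tilde{G}_{n} \varphi$, then it contains an atom of norm $\gtrsim 1$ and scale $\sim \lambda_{n}$ whose cube is within $O(\lambda_{n})$ of $\xi_{n}$. These constants do not depend on $n$.

Since $\phi \neq 0$, $g_{n}$ contains such an atom for all large $n$. If $G_{n}^{\ast}(f_{n} - g_{n})$ did not tend weakly to zero, then $f_{n} - g_{n}$ would also contain one for infinitely many $n$. For large $n$ both atoms are heavy and their scales are marked. The scales are comparable, so they lie in the same window. The two cubes are at distance $O(\bar{\lambda})$, so by $(\ref{3.6})$ the atoms belong to the same cluster. This contradiction proves (b).
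\end{proof}

\section{Local well--posedness}\label{s4}
For $d \geq 3$ the nonlinearity is not a polynomial, so we include the local theory. The argument rests on the decomposition into frequency cubes of \cite{Bo93}, which was adapted to such nonlinearities in the critical setting in \cite{KK24}. Write $\delta_{h} u(x) = u(x - h) - u(x)$ and
\[
\cI H(t) = -i \int_{0}^{t} e^{i(t - t') \Delta} H(t') dt'.
\]
For $0 < \sigma < 1$ put
\[
\| u \|_{\Lambda_{r}^{\sigma}(J)} = \| u \|_{L^{r}(J)} + \sup_{h \neq 0} |h|^{-\sigma} \| \delta_{h} u \|_{L^{r}(J)} \sim \sup_{L} L^{\sigma} \| P_{L} u \|_{L^{r}(J)}.
\]
A \emph{solution} on a compact interval $J$ is a function $u \in C(J; H^{s})$ that lies in $\Lambda_{p}^{\sigma}(J)$ for some $\sigma > 0$ and satisfies $(\ref{1.2})$ in the sense of distributions. The real derivative of $F$ obeys
\begin{equation}\label{4.1}
|F'(z)| \lesssim |z|^{a}, \qquad |F'(z) - F'(z')| \lesssim |z - z'|^{\beta} (|z| + |z'|)^{a - \beta}.
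\end{equation}

\begin{proposition}\label{p2}
Let $0 < s < 1$. If $\| \phi \|_{H^{s}} \leq B$, then $(\ref{1.2})$ has a solution on $[-T, T]$, where $T = T(s, B) > 0$, and this solution depends continuously on $\phi$. A solution on a compact interval $J$ is determined by its value at one time, conserves mass, and lies in $\Lambda_{p}^{\sigma}(J)$ for every $\sigma < s$.
\end{proposition}

\begin{proof}
Let $0 \in J$ and $|J| \leq 1$. For small $\kappa > 0$ define
\[
\| w \|_{S} = \| w \|_{L_{t}^{\infty} L_{x}^{2}} + \sup_{L} L^{-\kappa} \Big\| \Big( \sum_{Q \in \cD_{L}} \| P_{Q} w(t) \|_{L_{x}^{p}}^{2} \Big)^{1/2} \Big\|_{L_{t}^{p}(J)}.
\]
By \cite{BD15}, or by summing $(\ref{3.3})$ over subintervals, $\| e^{it \Delta} f \|_{L^{p}(J)} \lesssim L^{\kappa} \| f \|_{L^{2}}$ whenever the spectrum of $f$ has diameter $O(L)$. Minkowski's inequality then gives $\| e^{it \Delta} \phi \|_{S} \leq C \| \phi \|_{L^{2}}$. Suppose each $H_{Q}$, $Q \in \cD_{L}$, has spectrum within $O(L)$ of $Q$ or of $-Q$. By duality, almost orthogonality in $L^{2}$, Minkowski's inequality, and the Christ--Kiselev lemma \cite{CK01},
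\begin{equation}\label{4.2}
\Big\| \cI \sum_{Q} H_{Q} \Big\|_{S} \lesssim L^{\kappa} \Big\| \Big( \sum_{Q} \| H_{Q}(t) \|_{L_{x}^{p'}}^{2} \Big)^{1/2} \Big\|_{L_{t}^{p'}(J)}.
\end{equation}

Let $w = u - v$ and write $F(u) - F(v) = V_{1} w + V_{2} \bar{w}$ by the fundamental theorem of calculus. Put $r = p / a$, so that $1/p' = 1/r + 1/p$. By $(\ref{4.1})$, $\| V_{i} \|_{\Lambda_{r}^{\beta \sigma}} \lesssim (\| u \|_{\Lambda_{p}^{\sigma}} + \| v \|_{\Lambda_{p}^{\sigma}})^{a}$. Apply $(\ref{4.2})$ with $H_{Q} = (P_{L} V_{1}) P_{Q} w + (P_{L} V_{2}) \overline{P_{Q} w}$. The right side is $\lesssim L^{2 \kappa} \sum_{i} \| P_{L} V_{i} \|_{L^{r}} \| w \|_{S}$. If $2 \kappa < \beta \sigma$ we can sum in $L$, and
\begin{equation}\label{4.3}
\| \cI(F(u) - F(v)) \|_{S} \lesssim (\| u \|_{\Lambda_{p}^{\sigma}} + \| v \|_{\Lambda_{p}^{\sigma}})^{a} \| u - v \|_{S}.
\end{equation}

Take $\sigma = s/2$ and $\kappa < \beta s / 4$. Consider the complete metric space of $u \in C(J; L^{2})$ with
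\begin{equation}\label{4.4}
\| u \|_{S} \leq 2C \| \phi \|_{L^{2}}, \qquad \| \delta_{h} u \|_{S} \leq 2C \| \delta_{h} \phi \|_{L^{2}} \quad \text{for all } h,
\end{equation}
with the metric of $S$. Such a $u$ satisfies $\| P_{L} u \|_{S} \lesssim B L^{-s}$, and hence
\begin{equation}\label{4.5}
\| P_{L} u \|_{L^{p}(J)} \lesssim B \min(L^{\kappa - s}, |J|^{1/p} L^{d/2}).
\end{equation}
Thus $\| u \|_{\Lambda_{p}^{s/2}} \lesssim |J|^{c} B$ for some $c > 0$. Use $(\ref{4.3})$ with $v = 0$, with $v$ a translate of $u$, and with $v$ another element of the space. It follows that $u \mapsto e^{it \Delta} \phi + \cI F(u)$ is a contraction if $|J|$ is small in terms of $B$, and that the fixed point is a Lipschitz function of $\phi$ from $L^{2}$ to $S$. Recall that
\[
\| f \|_{H^{s}}^{2} \sim \| f \|_{L^{2}}^{2} + \int_{|h| \leq 1} \| \delta_{h} f \|_{L^{2}}^{2} |h|^{-d - 2s} dh.
\]
By $(\ref{4.4})$, the contribution of small $h$ is small uniformly in $t$ and uniformly for $\phi$ in a compact subset of $H^{s}$. This gives continuity in $H^{s}$, both in $t$ and in $\phi$.

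Any solution $u \in \Lambda_{p}^{\sigma}$ has $F(u) \in \Lambda_{p'}^{\sigma}$, so $(\ref{4.2})$ shows that $u \in S$ when $\kappa < \sigma$. Its $\Lambda_{p}^{\sigma/2}$ norm tends to zero as the interval shrinks. Uniqueness now follows from $(\ref{4.3})$. Since $\kappa$ may be arbitrarily small, uniqueness and $(\ref{4.5})$ give $u \in \Lambda_{p}^{\sigma}(J)$ for all $\sigma < s$. Finally, integrate $\frac{d}{dt} M(P_{\leq L} u) = 2 \operatorname{Im} \int P_{\leq L} F(u) \overline{P_{\leq L} u} \, dx$ in time and let $L \rightarrow \infty$. Since $u \in L^{p}$ and $F(u) \in L^{p'}$, mass is conserved.
\end{proof}

By duality and the Christ--Kiselev lemma, $(\ref{3.3})$ implies
\begin{equation}\label{4.6}
\| \cI H \|_{L^{p}(J)} \lesssim_{\epsilon} \| H \|_{L^{p'}(J)}
\end{equation}
if $0 \in J$, $|J| \leq N^{-\epsilon}$, and $H$ has spectrum in $|\xi| \leq 2N$. This allows us to control each frequency of a solution in terms of its $L^{p}$ norm.

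\begin{lemma}\label{l4}
Let $0 < \epsilon < s < 1$, $N \geq 1$, and $c_{L} = L^{-s} \max(1, N/L)^{1 - s}$. Suppose $u$ is a solution on $J$, $|J| \leq 1$, and $\| P_{L} u \|_{L_{t}^{\infty} L_{x}^{2}} \leq B c_{L}$ for all dyadic $L$. Then for all $L$ and $h$,
\begin{equation}\label{4.7}
\| P_{L} u \|_{L^{p}(J)} + \frac{\| \delta_{h} u \|_{L^{p}(J)}}{1 + L |h|} \lesssim_{s, \epsilon} (1 + \| u \|_{L^{p}(J)}) B L^{\epsilon} c_{L}.
\end{equation}
\end{lemma}

\begin{proof}
First suppose $\| u \|_{L^{p}(J)} \leq \eta$, where $\eta = \eta(s, \epsilon)$ is small. Let $\gamma = \sup_{L} L^{-\epsilon} c_{L}^{-1} \| P_{L} u \|_{L^{p}(J)}$, which is finite by Proposition $\ref{p2}$. Since $L c_{L}$ is nondecreasing and $L^{s} c_{L}$ is nonincreasing,
\begin{equation}\label{4.8}
\| \delta_{h} u \|_{L^{p}(J)} \lesssim \gamma \sum_{L'} \min(1, L' |h|) L'^{\epsilon} c_{L'} \lesssim \gamma (1 + L |h|) L^{\epsilon} c_{L}.
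\end{equation}
For $L \geq 2$ the kernel of $P_{L}$ has mean zero, and $\| \delta_{h} F(u) \|_{L^{p'}} \lesssim \eta^{a} \| \delta_{h} u \|_{L^{p}}$. Hence $\| P_{L} F(u) \|_{L^{p'}(J)} \lesssim \eta^{a} \gamma L^{\epsilon} c_{L}$. Divide $J$ into $O(L^{\epsilon})$ intervals of length at most $L^{-\epsilon}$, apply $(\ref{3.3})$ and $(\ref{4.6})$ on each, and take the $\ell^{p}$ sum. Since $p' \leq p$,
\[
\| P_{L} u \|_{L^{p}(J)} \lesssim L^{\epsilon / p} B c_{L} + \| P_{L} F(u) \|_{L^{p'}(J)} \lesssim (B + \eta^{a} \gamma) L^{\epsilon} c_{L}.
\]
For $L = 1$ this bound follows from Bernstein's inequality. Thus $\gamma \lesssim B$. In general, divide $J$ into $O(1 + \| u \|_{L^{p}(J)}^{p})$ intervals on which the $L^{p}$ norm is at most $\eta$, and take the $\ell^{p}$ sum again.
\end{proof}

\section{The long time Strichartz estimate}
\begin{theorem}[Long time Strichartz estimate]\label{t6}
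Let $0 < s < 1$, $M < M_{\ast}$, and $\epsilon > 0$. If $u$ is a solution on $J$, $|J| \leq 1$, $M(u) \leq M$, and $\| u \|_{L^{\infty}(J; H^{s})} \leq B$ with $B \geq 1$, then
\begin{equation}\label{5.1}
\| u \|_{L^{p}(J)} \lesssim_{s, M, \epsilon} B^{\epsilon}.
\end{equation}
\end{theorem}

Throughout this section $N_{n} \rightarrow \infty$ and $J_{n} = [0, T_{n}]$, where $T_{n} \leq N_{n}^{-\epsilon'}$ for a fixed $\epsilon' \in (0, 1]$. We pass to subsequences freely. By $(\ref{3.3})$ and $(\ref{4.6})$, the operators
\[
\cL_{n} = e^{it \Delta} P_{\leq N_{n}} : L^{2} \rightarrow L^{p}(J_{n}), \qquad \cK_{n} = \cI P_{\leq N_{n}} : L^{p'}(J_{n}) \rightarrow L^{p}(J_{n})
\]
are bounded uniformly in $n$. A frame acts on functions on $\R^{1 + d}$ by
\[
\cG_{n} V(t, x) = \lambda_{n}^{d/2} e^{i(\xi_{n} \cdot x - (t - t_{n}) |\xi_{n}|^{2})} V \big( \lambda_{n}^{2}(t - t_{n}), \lambda_{n} [x - x_{n} - 2(t - t_{n}) \xi_{n}] \big).
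\]
We have $\| \cG_{n} V \|_{L^{p}} \leq \| V \|_{L^{p}}$, $\| \lambda_{n}^{2} \cG_{n} H \|_{L^{p'}} \leq \| H \|_{L^{p'}}$, and $F(\cG_{n} V) = \lambda_{n}^{2} \cG_{n} F(V)$. Two frames are \emph{orthogonal} if
\begin{equation}\label{5.2}
\frac{\lambda_{n}}{\lambda_{n}'} + \frac{\lambda_{n}'}{\lambda_{n}} + \frac{|\xi_{n} - \xi_{n}'|}{\lambda_{n}} + \lambda_{n}^{2} |t_{n} - t_{n}'| + \lambda_{n} |z_{n}| \rightarrow \infty, \qquad z_{n} = [x_{n}' - x_{n} - 2(t_{n}' - t_{n}) \xi_{n}].
\end{equation}

\begin{lemma}\label{l5}
For orthogonal frames, $\phi, \phi' \in L^{2}(\R^{d})$, and $V, V' \in L^{p}(\R^{1 + d})$,
\begin{equation}\label{5.3}
\langle G_{n} \phi, G_{n}' \phi' \rangle \rightarrow 0, \qquad \| \cG_{n} V \, \cG_{n}' V' \|_{L^{p/2}(J_{n})} \rightarrow 0.
\end{equation}
If two frames are not orthogonal, then along a subsequence there is for each $\phi'$ a $\phi$ such that $\| G_{n}' \phi' - G_{n} \phi \|_{L^{2}} \rightarrow 0$.
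\end{lemma}

\begin{proof}
By density assume $\hat{\phi}, \hat{\phi}' \in C_{0}^{\infty}$, and use $(\ref{3.2})$. In the variable $\zeta = (\xi - \xi_{n}) / \lambda_{n}$, the phases of the two frames differ on $\Gamma^{\ast}$ by a constant plus
\[
\lambda_{n}^{2} (t_{n}' - t_{n}) |\zeta|^{2} - \lambda_{n} z_{n} \cdot \zeta \pmod{2 \pi}.
\]
If the quantity in $(\ref{5.2})$ is bounded, all relative parameters converge along a subsequence, which proves the last assertion. Now let the frames be orthogonal. If one of the first three terms in $(\ref{5.2})$ diverges, the inner product tends to zero by the size and support of $(\ref{3.2})$. Otherwise, if the fourth term diverges, use $(\ref{3.5})$, summation by parts, and $|t_{n} - t_{n}'| \leq T_{n} \rightarrow 0$. If only the last term diverges, use Poisson summation.

For the second limit assume that $V$ and $V'$ are bounded and compactly supported. It suffices to show that the supports of $\cG_{n} V$ and $\cG_{n}' V'$ meet in a set of measure $o((\lambda_{n} \lambda_{n}')^{-(d + 2)/2})$. This is clear if the ratio of the scales diverges, so let $\lambda_{n} \sim \lambda_{n}'$. Suppose $v_{n} = |\xi_{n} - \xi_{n}'|$ satisfies $v_{n} / \lambda_{n} \rightarrow \infty$. The centers of the two supports move with relative speed $2 v_{n}$. During a time $O(\lambda_{n}^{-2})$ they come within $O(\lambda_{n}^{-1})$ of each other on $O(1 + v_{n} \lambda_{n}^{-2})$ occasions, each of duration $O((v_{n} \lambda_{n})^{-1})$. The total duration is $o(\lambda_{n}^{-2})$, as required. In the remaining cases the supports are eventually disjoint.
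\end{proof}

Call a bounded sequence $f_{n} \in L^{2}$ \emph{tight} if $\| f_{n} - P_{\leq c N_{n}} f_{n} \|_{L^{2}} \rightarrow 0$ for every $c > 0$. Call a frame \emph{admissible} if $\lambda_{n} + |\xi_{n}| = o(N_{n})$.

\begin{lemma}\label{l6}
Let $f_{n}$ be tight, with $M(f_{n}) \leq M$. Along a subsequence there are pairwise orthogonal admissible frames and functions $\phi^{j}$, finite or infinite in number, such that $\sum_{j} M(\phi^{j}) \leq M$ and
\begin{equation}\label{5.4}
\lim_{k} \limsup_{n} \| \cL_{n} r_{n}^{k} \|_{L^{p}(J_{n})} = 0, \qquad r_{n}^{k} = f_{n} - \sum_{j \leq k} G_{n}^{j} \phi^{j}.
\end{equation}
\end{lemma}

\begin{proof}
If $\lambda_{n} + |\xi_{n}| \gtrsim N_{n}$, then $(\ref{3.2})$ gives $\lim_{c \rightarrow 0} \limsup_{n} \| P_{\leq c N_{n}} G_{n} \varphi \|_{L^{2}} = 0$ for every $\varphi$. So a frame along which a tight sequence has a nonzero weak limit is admissible. For an admissible frame, $G_{n} \phi$ is tight.

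For a sequence $r = (r_{n})$, let $\alpha(r)$ be the supremum of the norms of the weak limits of $G_{n}^{\ast} r_{n}$, over all subsequences and frames. Start with $r^{0} = f$. Suppose $r^{k}$ is tight and $(G_{n}^{j})^{\ast} r_{n}^{k} \rightharpoonup 0$ for $j \leq k$. If $\alpha(r^{k}) = 0$, stop. Otherwise choose a frame with $(G_{n}^{k + 1})^{\ast} r_{n}^{k} \rightharpoonup \phi^{k + 1}$ and $\| \phi^{k + 1} \|_{L^{2}} \geq \alpha(r^{k}) / 2$. By the last part of Lemma $\ref{l5}$, this frame is orthogonal to the earlier ones. By $(\ref{5.3})$, $r^{k + 1}$ has the properties assumed of $r^{k}$. Also $M(r_{n}^{k + 1}) = M(r_{n}^{k}) - M(\phi^{k + 1}) + o(1)$. After a diagonal argument, $\sum M(\phi^{j}) \leq M$, and therefore $\alpha(r^{k}) \rightarrow 0$. Since $P_{\leq N_{n}} r_{n}^{k} = r_{n}^{k} + o(1)$ in $L^{2}$, Theorem $\ref{t5}$(b) gives $(\ref{5.4})$.
\end{proof}

\begin{lemma}\label{l7}
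Take an admissible frame with $-\lambda_{n}^{2} t_{n} \rightarrow t_{\ast} \in [-\infty, 0]$. Let $\phi \in L^{2}(\R^{d})$, $H \in L^{p'}(\R^{1 + d})$, and $V(t) = e^{it \Delta} \phi - i \int_{t_{\ast}}^{t} e^{i(t - t') \Delta} H(t') dt'$. Then
\begin{equation}\label{5.5}
\| \cG_{n} V - \cL_{n} G_{n} \phi - \cK_{n}(\lambda_{n}^{2} \cG_{n} H) \|_{L^{p}(J_{n})} \rightarrow 0.
\end{equation}
\end{lemma}

\begin{proof}
All the operators involved are uniformly bounded. So we may assume that $\hat{\phi} \in C_{0}^{\infty}$ and that the spatial Fourier transform of $H$ lies in $C_{0}^{\infty}((\R \setminus \{ t_{\ast} \}) \times \R^{d})$. Define $\tilde{\cG}_{n}$ like $\cG_{n}$, but summing over all representatives. Periodization commutes with the linear equation, and the frame is admissible. Hence for large $n$,
\[
\tilde{\cG}_{n} V = \cL_{n} \tilde{G}_{n} \phi + \cK_{n}(\lambda_{n}^{2} \tilde{\cG}_{n} H).
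\]
By rapid decay in space, $\lambda_{n}^{2} (\tilde{\cG}_{n} - \cG_{n}) H \rightarrow 0$ in $L^{p'}$. Likewise $(\tilde{\cG}_{n} - \cG_{n}) V \rightarrow 0$ in $L^{p}$ on $|t - t_{n}| \leq \rho \lambda_{n}^{-2}$, for each fixed $\rho$. On the rest of $J_{n}$, $\cG_{n} V$ is uniformly small in $L^{p}$ when $\rho$ is large. There $\tilde{\cG}_{n} V = e^{it \Delta} \tilde{G}_{n} \phi_{\pm}$ on either side of $t_{n}$, for fixed $\phi_{\pm}$ with $\hat{\phi}_{\pm} \in C_{0}^{\infty}$.

If $(\ref{5.5})$ failed, there would therefore be a subsequence and intervals $J_{n}' \subset J_{n}$ with $\lambda_{n}^{2} \dist(t_{n}, J_{n}') \rightarrow \infty$ and $\| e^{it \Delta} \tilde{G}_{n} \phi_{\pm} \|_{L^{p}(J_{n}')} \gtrsim 1$. Theorem $\ref{t5}$(b) would give a frame with $t_{n}' \in J_{n}'$ along which $G_{n} \phi_{\pm}$ has a nonzero weak limit. That frame is orthogonal to the given one, contradicting $(\ref{5.3})$.
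\end{proof}

\begin{proof}[Proof of Theorem $\ref{t6}$]
We may assume $\epsilon \leq 1$. Let $A = C(M) M^{1/2} + 1$, with $C(M)$ as in Theorem $\ref{t3}$. It suffices to prove that $\| u \|_{L^{p}(J)} < A$ when $B$ is large and $|J| \leq B^{-\epsilon}$, since $(\ref{5.1})$ then follows by subdivision. Suppose this is false. After translating and shortening the intervals, we have $B_{n} \rightarrow \infty$ and solutions $u_{n}$ on $J_{n} = [0, T_{n}]$ with
\[
T_{n} \leq B_{n}^{-\epsilon}, \qquad M(u_{n}) \leq M, \qquad \| u_{n} \|_{L^{\infty}(J_{n}; H^{s})} \leq B_{n}, \qquad \| u_{n} \|_{L^{p}(J_{n})} = A.
\]
Choose dyadic $N_{n} \sim B_{n}^{4/s}$ and $\epsilon' = \epsilon s / 8$. Then $u_{n}(0)$ is tight. By Lemma $\ref{l4}$ with $N = 1$, $\| u_{n} - P_{\leq N_{n}} u_{n} \|_{L^{p}(J_{n})} \lesssim_{A} B_{n} N_{n}^{-s/2} \rightarrow 0$. Therefore
\begin{equation}\label{5.6}
u_{n} = \cL_{n} u_{n}(0) + \cK_{n} F(u_{n}) + o(1) \qquad \text{in } L^{p}(J_{n}).
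\end{equation}

Apply Lemma $\ref{l6}$ to $u_{n}(0)$. Let $V^{j}$ solve $(\ref{2.1})$ with $\phi = \phi^{j}$ and $t_{\ast} = -\lim (\lambda_{n}^{j})^{2} t_{n}^{j}$. Put $v_{n}^{j} = \cG_{n}^{j} V^{j}$ and $w_{n}^{k} = \sum_{j \leq k} v_{n}^{j}$. By $(\ref{5.3})$ and Theorem $\ref{t3}$,
\begin{equation}\label{5.7}
\limsup_{n} \| w_{n}^{k} \|_{L^{p}(J_{n})}^{p} \leq \sum_{j} \| V^{j} \|_{L^{p}}^{p} \leq C(M)^{p} \sum_{j} M(\phi^{j})^{p/2} \leq (A - 1)^{p}.
\end{equation}
Also $|F(w_{n}^{k}) - \sum_{j \leq k} F(v_{n}^{j})| \lesssim_{k} \sum_{i \neq j} |v_{n}^{i}| |v_{n}^{j}|^{a}$, and the right side tends to zero in $L^{p'}(J_{n})$ by $(\ref{5.3})$ and H{\"o}lder's inequality. Combining this with $(\ref{5.4})$, $(\ref{5.6})$, and Lemma $\ref{l7}$ for $H = F(V^{j})$,
\[
u_{n} - w_{n}^{k} = \cK_{n}(F(u_{n}) - F(w_{n}^{k})) + e_{n}^{k}, \qquad \lim_{k} \limsup_{n} \| e_{n}^{k} \|_{L^{p}(J_{n})} = 0.
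\]
For large $n$, divide $J_{n}$ into $O_{A, \eta}(1)$ consecutive intervals $I_{m}$ on which $u_{n}$ and $w_{n}^{k}$ have $L^{p}$ norm at most $\eta$. Let $y_{m} = \| u_{n} - w_{n}^{k} \|_{L^{p}(I_{1} \cup \dots \cup I_{m})}$ and $y_{0} = 0$. Since $\cK_{n} H(t)$ depends only on earlier times,
\[
y_{m} \leq \| e_{n}^{k} \|_{L^{p}(J_{n})} + C A^{a} y_{m - 1} + C \eta^{a} y_{m}.
\]
Taking $C \eta^{a} \leq \frac{1}{2}$ gives $\| u_{n} - w_{n}^{k} \|_{L^{p}(J_{n})} \lesssim \| e_{n}^{k} \|_{L^{p}(J_{n})}$, with a constant independent of $n$ and $k$. Let $n \rightarrow \infty$ and then $k \rightarrow \infty$. By $(\ref{5.7})$, $A \leq A - 1$, a contradiction.
\end{proof}

\section{Modified energy}
We use the modified energies $E(P_{\leq L} u)$ for all large $L$ at once. First we check that they are coercive.

\begin{lemma}\label{l8}
If $M(v) \leq M < M_{\ast}$, then $E(v) \lesssim_{M} \| v \|_{H^{1}}^{2}$ and $\| v \|_{H^{1}}^{2} \leq C_{M}(E(v) + C_{M})$.
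\end{lemma}

\begin{proof}
The first bound is the Gagliardo--Nirenberg inequality, and the second is clear if $\mu = 1$. If $\mu = -1$, use the sharp inequality $\frac{1}{p} \| f \|_{L^{p}}^{p} \leq \frac{1}{2} (M(f) / M_{\ast})^{2/d} \| \nabla f \|_{L^{2}}^{2}$ on $\R^{d}$ from \cite{We83}. Take a smooth $\chi$ supported in the interior of $\cF$, with $0 \leq \chi \leq 1$ and $\int \chi^{p} \geq 1 - \kappa$. Apply the inequality to $\chi(\cdot - y) v$ and average over $y \in \cF$. The cross term averages to zero, so
\[
\frac{1 - \kappa}{p} \| v \|_{L^{p}}^{p} \leq \frac{1}{2} (M / M_{\ast})^{2/d} \big( \| \nabla v \|_{L^{2}}^{2} + M \| \nabla \chi \|_{L^{2}}^{2} \big).
\]
Choose $\kappa$ with $(M / M_{\ast})^{2/d} < 1 - \kappa$.
\end{proof}

\begin{proposition}\label{p3}
Let $0 < s < 1$, $M < M_{\ast}$, and let $N$ be dyadic. Suppose $u$ is a solution on $J = [t_{0}, t_{1}]$, $|J| \leq 1$, $M(u) \leq M$, and
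\begin{equation}\label{6.1}
\| P_{\leq L} u(t) \|_{H^{1}} \leq B L^{1 - s} \qquad \text{for all dyadic } L \geq N
\end{equation}
on $J$. Then for every $\epsilon > 0$ and dyadic $L \geq N$,
\begin{equation}\label{6.2}
|E(P_{\leq L} u(t_{1})) - E(P_{\leq L} u(t_{0}))| \lesssim_{s, M, B, \epsilon} L^{2 - 2s - \beta s + \epsilon}.
\end{equation}
\end{proposition}

\begin{proof}
By $(\ref{6.1})$, $\| P_{L'} u(t) \|_{L^{2}} \lesssim B c_{L'}$ for all $L'$, with $c_{L'}$ as in Lemma $\ref{l4}$. In particular $\| u(t) \|_{H^{s/2}} \lesssim BN$. Fix $L \geq N$ and a small $\kappa > 0$. Theorem $\ref{t6}$, with $s/2$ in place of $s$, gives $\| u \|_{L^{p}(J)} \lesssim L^{\kappa}$. Lemma $\ref{l4}$ then gives
\begin{equation}\label{6.3}
\| \delta_{h} u \|_{L^{p}(J)} \lesssim (1 + L |h|) L^{2 \kappa - s}, \qquad \| P_{L'} u \|_{L^{p}(J)} \lesssim \frac{L^{1 - s + 2 \kappa}}{L'} \quad (L' \leq 2L).
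\end{equation}

Let $v = P_{\leq L} u$ and $\cR = P_{\leq L} F(u) - F(v)$. Then $i v_{t} = -\Delta v + F(v) + \cR$, and
\begin{equation}\label{6.4}
\frac{d}{dt} E(v) = \operatorname{Im} \int \overline{(-\Delta v + F(v))} \, \cR \, dx.
\end{equation}
By $(\ref{6.3})$, $\| \Delta v \|_{L^{p}(J)} \lesssim L^{2 - s + 2 \kappa}$. By Bernstein's inequality and the mass bound, $\| P_{L'} u \|_{L^{\infty}(J)}^{a} \lesssim L'^{2}$. Hence for $L' \leq 2L$,
\[
\| P_{L'} u \|_{L^{p(1 + a)}(J)}^{1 + a} \leq \| P_{L'} u \|_{L^{p}(J)} \| P_{L'} u \|_{L^{\infty}(J)}^{a} \lesssim L' L^{1 - s + 2 \kappa}.
\]
Summing a geometric series, $\| F(v) \|_{L^{p}(J)} = \| v \|_{L^{p(1 + a)}(J)}^{1 + a} \lesssim L^{2 - s + 2 \kappa}$ as well.

We estimate $\cR$ in the manner of \cite{CET94}. Let $k_{L}(h) = L^{d} k_{1}(Lh)$ be the kernel of $P_{\leq L}$ on $\R^{d}$. It has integral one, and $\int k_{L}(h) (u(x - h) - v(x)) dh = 0$. Therefore
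\[
\cR(x) = \int k_{L}(h) \big( F(u(x - h)) - F(v(x)) - F'(v(x)) (u(x - h) - v(x)) \big) dh.
\]
By $(\ref{4.1})$, the expression in parentheses is $O(|u(x - h) - v(x)|^{1 + \beta} (|u(x - h)| + |v(x)|)^{a - \beta})$. By $(\ref{6.3})$, $\| u(\cdot - h) - v \|_{L^{p}(J)} \lesssim (1 + L |h|) L^{2 \kappa - s}$. Since $p' (1 + a) = p$, H{\"o}lder's inequality gives
\begin{equation}\label{6.5}
\| \cR \|_{L^{p'}(J)} \lesssim L^{-(1 + \beta) s + O(\kappa)}.
\end{equation}
Integrating $(\ref{6.4})$ over $J$ and taking $\kappa$ small proves $(\ref{6.2})$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t2}$]
By time reversal it is enough to consider $t \geq 0$. Let $M = M(\phi)$, fix $T \geq 1$, and let $0 < \epsilon < \beta s$. Suppose the solution exists and satisfies $(\ref{6.1})$ on $[0, T_{0}] \subset [0, T]$, with $B$ and $N$ to be chosen. We have $M(P_{\leq L} u(t)) \leq M$. Summing $(\ref{6.2})$ over unit intervals and using Lemma $\ref{l8}$, we obtain for $t \leq T_{0}$ and $L \geq N$
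\begin{equation}\label{6.6}
\| P_{\leq L} u(t) \|_{H^{1}}^{2} \leq C_{1} (1 + \| P_{\leq L} \phi \|_{H^{1}}^{2}) + C_{2} T L^{2 - 2s - \beta s + \epsilon}.
\end{equation}
Here $C_{1} \geq 1$ depends only on $M$, and $C_{2}$ depends only on $s$, $M$, $B$, and $\epsilon$. Choose $B$ in terms of $M$ and $\| \phi \|_{H^{s}}$ so that the first term is at most $\frac{1}{4} B^{2} L^{2 - 2s}$ for all $L \geq 1$. Then choose $N \sim T^{1/(\beta s - \epsilon)}$ so that the second term obeys the same bound for $L \geq N$. With these choices $(\ref{6.1})$ holds at $t = 0$ with $B/2$ in place of $B$, and on $[0, T_{0}]$ it improves to the same inequality with $B / \sqrt{2}$. The quantity $\sup_{L \geq N} L^{s - 1} \| P_{\leq L} u(t) \|_{H^{1}}$ is continuous in $t$, because $u \in C_{t} H^{s}$. Hence $(\ref{6.1})$ and $(\ref{6.6})$ hold for all $t \leq T$ at which the solution exists.

Multiply $(\ref{6.6})$ by $L^{2s - 2}$ and sum over dyadic $L \geq N$. Since $s < 1$,
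\[
\| u(t) - P_{\leq N} u(t) \|_{H^{s}}^{2} \lesssim 1 + \| \phi \|_{H^{s}}^{2} + T N^{-\beta s + \epsilon} \lesssim 1.
\]
Interpolating between the mass and $(\ref{6.1})$,
\[
\| P_{\leq N} u(t) \|_{H^{s}} \lesssim N^{s(1 - s)} \sim T^{s(1 - s)/(\beta s - \epsilon)}.
\]
The $H^{s}$ norm therefore stays bounded, and Proposition $\ref{p2}$ extends the solution to $[0, T]$. Since $1/\beta = \max(1, d/4)$ and $\epsilon$ is arbitrarily small, $(\ref{1.4})$ follows. Continuous dependence on $[0, T]$ follows by iterating Proposition $\ref{p2}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t1}$]
For $0 < s < 1$ this is the case $d = 1$ of Theorem $\ref{t2}$. For $s \geq 1$, conservation of energy and Lemma $\ref{l8}$ bound the $H^{1}$ norm, and the result follows from the local theory and persistence of regularity in \cite{Bo93}.
\end{proof}

\begin{thebibliography}{DFGGL26}

\bibitem[BV07]{BV07} P. B{\'e}gout and A. Vargas, \emph{Mass concentration phenomena for the $L^{2}$-critical nonlinear Schr{\"o}dinger equation}, Trans. Amer. Math. Soc. 359 (2007), 5257--5282.

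\bibitem[Bo93]{Bo93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem[Bo04]{Bo04} J. Bourgain, \emph{A remark on normal forms and the ``$I$-method'' for periodic NLS}, J. Anal. Math. 94 (2004), 125--157.

\bibitem[BD15]{BD15} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^{2}$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem[BGT04]{BGT04} N. Burq, P. G{\'e}rard, and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr{\"o}dinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem[CK07]{CK07} R. Carles and S. Keraani, \emph{On the role of quadratic oscillations in nonlinear Schr{\"o}dinger equations II. The $L^{2}$-critical case}, Trans. Amer. Math. Soc. 359 (2007), 33--62.

\bibitem[CK01]{CK01} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

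\bibitem[CKSTT02]{CKSTT02} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr{\"o}dinger equation}, Math. Res. Lett. 9 (2002), 659--682.

\bibitem[CET94]{CET94} P. Constantin, W. E, and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem[DFGGL26]{DFGGL26} Y. Deng, C. Fan, S. Guo, Z. Guo, and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem[DPST07]{DPST07} D. De Silva, N. Pavlovi{\'c}, G. Staffilani, and N. Tzirakis, \emph{Global well-posedness for a periodic nonlinear Schr{\"o}dinger equation in 1D and 2D}, Discrete Contin. Dyn. Syst. 19 (2007), 37--65.

\bibitem[Do12]{Do12} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^{2}$-critical nonlinear Schr{\"o}dinger equation when $d \geq 3$}, J. Amer. Math. Soc. 25 (2012), 429--463.

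\bibitem[Do15]{Do15} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr{\"o}dinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.

\bibitem[Do16a]{Do16a} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^{2}$-critical, nonlinear Schr{\"o}dinger equation when $d = 1$}, Amer. J. Math. 138 (2016), 531--569.

\bibitem[Do16b]{Do16b} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^{2}$-critical, nonlinear Schr{\"o}dinger equation when $d = 2$}, Duke Math. J. 165 (2016), 3435--3516.

\bibitem[Do26]{Do26} B. Dodson, \emph{Global well-posedness for the mass-critical nonlinear Schr{\"o}dinger equation on $\T$}, arXiv:2607.02257.

\bibitem[GK91]{GK91} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.

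\bibitem[HK24]{HK24} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^{2}$}, Forum Math. Pi 12 (2024), e14.

\bibitem[HK26]{HK26} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr{\"o}dinger equation on $\T^{2}$}, arXiv:2502.17073.

\bibitem[IP12]{IP12} A. Ionescu and B. Pausader, \emph{The energy-critical defocusing NLS on $\T^{3}$}, Duke Math. J. 161 (2012), 1581--1612.

\bibitem[KV13]{KV13} R. Killip and M. Visan, \emph{Nonlinear Schr{\"o}dinger equations at critical regularity}, Clay Math. Proc. 17 (2013), 325--437.

\bibitem[Ki14]{Ki14} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr{\"o}dinger equation}, Proc. Amer. Math. Soc. 142 (2014), 2649--2660.

\bibitem[KK24]{KK24} B. Kwak and S. Kwon, \emph{Critical local well-posedness of the nonlinear Schr{\"o}dinger equation on the torus}, arXiv:2411.17147.

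\bibitem[LWX11]{LWX11} Y. Li, Y. Wu, and G. Xu, \emph{Global well-posedness for the mass-critical nonlinear Schr{\"o}dinger equation on $\T$}, J. Differential Equations 250 (2011), 2715--2736.

\bibitem[LSW26]{LSW26} R. Liang, S. Shen, and Y. Wang, \emph{Sharp Strichartz estimates on quadratic irrational tori}, arXiv:2609.21069.

\bibitem[Mc26]{Mc26} R. McConnell, \emph{On lattice points, short-time estimates, and global well-posedness of the quintic NLS on $\T$}, 2026.

\bibitem[MV98]{MV98} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^{2}$ solutions of the critical nonlinear Schr{\"o}dinger equation in 2D}, Int. Math. Res. Not. (1998), 399--425.

\bibitem[OT90]{OT90} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of solutions for the nonlinear Schr{\"o}dinger equation with quartic potential and periodic boundary condition}, Lecture Notes in Math. 1450 (1990), 236--251.

\bibitem[Qu26]{Qu26} C. Quinn, \emph{Lossless Strichartz estimates on rectangular tori over short time intervals}, arXiv:2601.09895.

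\bibitem[Sc24]{Sc24} R. Schippa, \emph{Improved global well-posedness for mass-critical nonlinear Schr{\"o}dinger equations on tori}, J. Differential Equations (2024).

\bibitem[SY26]{SY26} N. Skouloudis and J. Yu, \emph{Strichartz estimates and small-mass global well-posedness for the periodic quintic NLS in 1D}, arXiv:2606.00389.

\bibitem[Ta03]{Ta03} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003), 1359--1384.

\bibitem[We83]{We83} M. Weinstein, \emph{Nonlinear Schr{\"o}dinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem[Zy74]{Zy74} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974), 189--201.

\end{thebibliography}
\end{document}
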